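# Endoscopic transfer and the fundamental lemma for Brylinski–Deligne covering groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct endoscopic data and transfer factors for every Brylinski–Deligne cover of a quasi-split $p$-adic group with simply connected derived group. We prove that all test functions transfer, for covers of any degree and for every $p$, and that the transfers determine all regular orbital integrals. For large $p$ we prove the fundamental lemma for the unit element and for the Deligne–Lusztig functions on a hyperspecial subgroup.

## 1. Introduction

### 1.1. Setting

Let $F/\mathbb Q_p$ be a finite extension containing all $n$-th roots of unity. Write $\Gamma$ for its absolute Galois group, $O$ for its ring of integers and $k=\mathbb F_q$ for its residue field. Let $C$ be the group of complex roots of unity, and fix an embedding $\mu_n(F)\subset C$.

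Let $G$ be a quasi-split connected reductive $F$-group with simply connected derived group. Fix a Borel pair, with torus $T_0$, cocharacter lattice $Y$, roots $\Phi$ and Weyl group $W$. A central extension of $G$ by $\mathbf K_2$ [BD] gives a cover
$$1\to\mu_n\to\tilde G\to G(F)\to1$$
and a $W\rtimes\Gamma$-invariant quadratic form $Q:Y\to\mathbb Z$. Examples are Matsumoto's covers of all split simply connected groups and the Kazhdan–Patterson covers of $GL_r$.

Let $\tilde G_C$ be the push-out of $\tilde G$ to $C$. A *test function* is an $f\in C_c^\infty(\tilde G)$ with $f(z\tilde g)=z^{-1}f(\tilde g)$ for $z\in\mu_n$. We extend it to $\tilde G_C$ by the same rule.

Put $b(y,y')=Q(y+y')-Q(y)-Q(y')$, so that $b(\alpha^\vee,y)=Q(\alpha^\vee)\langle\alpha,y\rangle$. Set
$$Y^\sharp=\{y\in Y:b(y,Y)\subset n\mathbb Z\},\qquad n_\alpha=n/\gcd(n,Q(\alpha^\vee)).$$
Let $G^\sharp$ be the quasi-split group with torus $T^\sharp=Y^\sharp\otimes\mathbb G_m$, coroots $n_\alpha\alpha^\vee$ and roots $\alpha/n_\alpha$. Its dual group is the usual dual group of $\tilde G$ [GG].

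### 1.2. The problem and previous results

Gan and Gao [GG] pose the problem of developing endoscopy for these covers. Gan, Gao and Weissman [GGW] ask whether $Mp_{2r}$ is an anomaly or part of a general theory. The best results known to me are these.

- For the double cover $Mp_{2r}$, following Adams and Renard, Li proved transfer and the unit fundamental lemma [Li1] and stabilized the trace formula [Li3]. Luo proved the fundamental lemma for the whole spherical Hecke algebra (see [GGW]).
- Hiraga and Ikeda proved transfer for even-degree covers of $SL_2$ (see [Li2]).
- Flicker and Flicker–Kazhdan [FK] compared Kazhdan–Patterson covers with $GL_r$.
- Li [Li2] defined stable conjugacy for all Brylinski–Deligne covers of $Sp_{2r}$ and proved stability of epipelagic packets.
- The recent preprint [DZ] treats depth-zero supercuspidal L-packets of tame covers, and also uses Waldspurger's theorem on Lie algebras. Its formalism may overlap with §2, and I claim no priority for the notion of stable conjugacy.

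To my knowledge, neither transfer of arbitrary test functions nor the fundamental lemma was known for general root systems and general $n$.

### 1.3. New results

Put $\mathfrak c=T_0/W$. A *normalization* is a continuous section $\varsigma:\mathfrak c(F)\to\tilde G$ of $\tilde G\to\mathfrak c(F)$ whose values lie over regular, not necessarily semisimple, elements.

Normalizations exist. Each rational fibre of $G\to\mathfrak c$ contains a rational regular element [Ko1, §4], and the map is smooth there [St]. Local sections can be patched because $\mathfrak c(F)$ is totally disconnected.

To each endoscopic datum $\mathfrak e$ of $G^\sharp$, with endoscopic group $H$, §3 attaches a space $H^\natural$ and a transfer factor $\Delta$ depending on $\varsigma$. The space $H^\natural$ is a component of a group with identity component $H$. For the principal datum, $H^\natural=G^\sharp$.

**Theorem A (transfer).** Let $p$, $n$, $\varsigma$ and $\mathfrak e$ be arbitrary. For every test function $f$ there is $f^H\in C_c^\infty(H^\natural(F))$ such that
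$$SO_\delta(f^H)=\sum_{\gamma}\Delta(\delta,\tilde\gamma)\,O_{\tilde\gamma}(f)\tag{1}$$
for all $G$-regular $\delta\in H^\natural(F)$. The sum is over the conjugacy classes in $G(F)$ corresponding to $\delta$. If the right side vanishes for all $\mathfrak e$ and $\delta$, then all regular semisimple orbital integrals of $f$ vanish.

Suppose next that $G$ is reductive over $O$, with a fixed splitting of the cover over $K=G(O)$. Call $\varsigma$ *integral* if it sends $\mathfrak c(O)$ to elements of $K$ with regular reduction. Integral normalizations exist by Lang's theorem and Hensel's lemma. By "$p$ is large" we mean larger than a constant depending only on the root datum, $n$, the order of the endoscopic element, and the ramification index of $F/\mathbb Q_p$.

**Theorem B (fundamental lemma).** Let $\varsigma$ be integral and $p$ large. Let $f$ be the test function supported on $\mu_nK$ and equal to $\mathrm{vol}(K)^{-1}$ on $K$. If $\mathfrak e$ is unramified, (1) holds with
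$$f^H=\mathrm{vol}(H(O))^{-1}\,1_{H^\natural(O)}.$$
If $\mathfrak e$ is ramified, it holds with $f^H=0$. More generally, every Deligne–Lusztig function on $K$ has the explicit transfer given in §6.

For split simply connected $G$, a pinning determines a canonical normalization through Steinberg's cross-section. Theorem C in §7 shows that the resulting factors satisfy the global product formula and match principal series characters.

I do not treat the full spherical Hecke algebra, archimedean transfer or groups that are not quasi-split. I have not compared $\Delta$ with the earlier factors for $Mp_{2r}$.

### 1.4. Method and conventions

We follow the method of Kazhdan and Varshavsky [KV]. One descends to centralizers by the topological Jordan decomposition, takes logarithms, and shows that the transfer factors descend. One then combines Waldspurger's theorem on Fourier transforms with Springer's hypothesis.

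Two additions make this work for covers. First, the ways of lifting stable conjugacy form an explicit group (Lemma 1), whose components give the endoscopic spaces. Second, a section through the regular elements descends to a Kostant section in every centralizer, so the transfer factors descend without computation. The use of standard and nonstandard endoscopy together is borrowed from [W2] and [Li1].

Measures on reductive groups and their quotients come from invariant top forms which, over $\bar F$, are generators for the Chevalley $\mathbb Z$-model. Orbital integrals include the factor $|D|^{1/2}$, where $D$ is the Weyl discriminant. Thus
$$SO_\delta(f^H)=|D^H(\delta)|^{1/2}\int_{(H/H_\delta)(F)}f^H(h\delta h^{-1})\,dh,$$
where $H_\delta$ is the connected centralizer.

## 2. Lifting stable conjugacy

### 2.1. The étale description of the cover

We use a construction of Deligne, Gaitsgory and Zhao [De, Zh]. The $\mathbf K_2$-extension gives a pointed map of étale stacks
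$$\Theta:BG\to B^4\mu_n^{\otimes2}.$$
On a maximal torus, its geometric cohomology class is $Q\bmod n$, up to a universal sign. We also write $\Theta$ for its push-out to $A=C(1)$. Recall that $H^2(F,A)=C$ and $H^i(F,A)=0$ for $i>2$.

An automorphism $\gamma$ of a $G$-torsor $P$ over $F$ induces an automorphism of $\Theta(P)$. This is a point of the connected space $\mathrm{Map}(\mathrm{Spec}\,F,B^3A)$. The homotopy classes of paths from $0$ to this point form a $C$-torsor $\mathcal L(P,\gamma)$. These torsors form a central extension of $\mathrm{Aut}(P)$, functorial in $P$. For trivial $P$ it is $\tilde G_C$. With coefficients $\mu_n^{\otimes2}$ one obtains $\tilde G$.

Let $L\to G$ be a homomorphism from a connected reductive group, and let $s\in G$ centralize its image. Then $s$ is an automorphism of $BL\to BG$, hence of $\Theta|_{BL}$. It therefore defines a map $\tau_s:BL\to B^3A$, multiplicatively in $s$. Let $\Xi_L(s)$ be the étale sheaf of pointed null-homotopies of $\tau_s-\tau_s(1)$, where $1$ is the trivial torsor.

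The reduced cohomology of $BL_{\bar F}$ with coefficients in $A$ is $\mathrm{Hom}(\pi_1L,C)$ in degree $2$. It vanishes in degrees $0$ and $1$, and also in degree $3$ because $C$ is divisible. Hence $\Xi_L(s)$ is a torsor under $\mathrm{Hom}(\pi_1L,C)$. The construction works in families, is contravariant in $L$, and is multiplicative in $s$.

Suppose $s$ and $\zeta\in\Xi_L(s)$ are rational. Evaluating $\zeta$ on an $L$-torsor $P$ gives
$$c_P^\zeta:\mathcal L(1,s)\xrightarrow{\sim}\mathcal L(P\times^LG,s).$$
This map is functorial in $(L,P)$ and multiplicative in $(s,\zeta)$. If $L$ is a torus and $\kappa\in\mathrm{Hom}(X_*(L),C)^\Gamma$, then
$$c_P^{\kappa\zeta}=\langle P,\kappa\rangle\,c_P^\zeta.\tag{2}$$
Here $\langle P,\kappa\rangle\in H^2(F,A)$ is the pull-back along $P$ of the degree-two class $\kappa$. It is the Tate–Nakayama pairing, up to a universal sign that plays no role below.

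### 2.2. Computing $\Xi$

Let $\mathbb K=(\mathbb G_m\times C)/\{(z,z^{-1}):z\in\mu_n\}$. The map $(a,z)\mapsto(a,z)^{[n]}:=a^n$ from $\mathbb K$ to $\mathbb G_m$ has kernel $C$.

For a maximal torus $T\subset G$ and $t\in T$, define $b_t:X_*(T)\to\mathbb G_m$, multiplicatively in $t$, by $b_{y'(a)}(y)=a^{b(y,y')}$. Put
$$\mathcal T=\{(t,\xi):t\in T,\ \xi\in\mathrm{Hom}(X_*(T),\mathbb K),\ \xi^{[n]}=b_t\},\qquad\pi(t,\xi)=t.$$

**Lemma 1.**

(a) The family $t\mapsto\Xi_T(t)$ is canonically isomorphic to $\mathcal T$ as a group over $F$. If $x=(t,\xi)$ is rational and $\xi$ takes values in $\mathbb G_m$, then $c_P^x$ preserves the $\mu_n$-covers.

(b) Let $s\in T$ and $L=G_s$. Restriction to $T$ identifies $\Xi_L(s)$ with
$$\{\xi\in\mathrm{Hom}(\pi_1L,\mathbb K):\xi^{[n]}=b_s\}.$$
This identification is independent of $T\subset L$.

*Proof.* (a) On $BT\times BT$, the geometric class of $\Theta(P\otimes P')-\Theta(P)-\Theta(P')$ is $b$. Taking loops in $P'$ gives the family $\tau_t-\tau_t(1)$. It also turns the first Chern class of a character into its Kummer class. So $\Xi_T$ and $\mathcal T$ have the same class in $H^1(T_{\bar F},\mathrm{Hom}(X_*(T),C))$, once we fix the universal sign in the identification of $H^2$ above.

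Both torsors are pointed over $1\in T$, and $T$ is connected. There is therefore a unique pointed isomorphism between them. Uniqueness makes it Galois equivariant and compatible with homomorphisms of tori. Uniqueness over $T\times T$ makes it multiplicative. Since $BT_{\bar F}$ has no odd cohomology, the same argument works with coefficients $\mu_n^{\otimes2}$ and gives the last assertion.

(b) Work over $\bar F$. For a root $\alpha$, let $L_\alpha$ be generated by $T$ and the root groups of $\pm\alpha$. Its centre is $\ker\alpha$. For $t\in\ker\alpha$ we have $b_t(\alpha^\vee)=\alpha(t)^{Q(\alpha^\vee)}=1$. So if $\xi$ comes from $\Xi_{L_\alpha}(t)$, then $\varepsilon(t):=\xi(\alpha^\vee)$ lies in $C$. It does not depend on the choice of such a $\xi$.

We claim that the locally constant homomorphism $\varepsilon:\ker\alpha\to C$ is trivial. The group $\ker\alpha$ is generated by its identity component and $\alpha^\vee(-1)$. By the compatibility in (a), $\varepsilon(\alpha^\vee(-1))$ can be computed after pulling $\Theta$ back to $SL_2$. Pointed maps $BSL_r\to B^4\mu_n^{\otimes2}$ are classified by $Q(\alpha^\vee)\bmod n$, so this pull-back extends to $SL_3$. In $SL_3$ the kernel of a root is connected. This proves the claim.

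Thus $\Xi_L(s)$ maps into the stated set. Both are torsors under $\mathrm{Hom}(\pi_1L,C)$, so the map is bijective. As $T$ varies in the connected variety of maximal tori of $L$, this bijection between fixed discrete sets is constant. ∎

A point $g\in(G/T)(F)$ is a $T$-torsor $P_g=gT$ with a trivialization of $P_g\times^TG$. So each $x=(t,\xi)\in\mathcal T(F)$ gives a $C$-equivariant bijection $c_g^x$ from the fibre of $\tilde G_C$ over $t$ to the fibre over $gtg^{-1}$. Functoriality gives
$$c_{hg}^x=\mathrm{Int}(h)\circ c_g^x\qquad(h\in G(F)).\tag{3}$$
For $Sp_{2r}$, the need to choose a lift of $t$ was observed in [Li2].

**Lemma 2.** The lifts of $t\in T(F)$ are central in the preimage of $T(F)$ if and only if $t\in\pi(\mathcal T(F))$.

*Proof.* The commutator with $t$ is the action of $\mathrm{Aut}(1)=T(F)$ on $\mathcal L(1,t)$. It is obtained by taking loops in $\tau_t-\tau_t(1)$. Hence it is, up to sign, the cup product with the class of $\Xi_T(t)$ in
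$$H^1(F,\mathrm{Hom}(X_*(T),C))=H^2(F,X^*(T)).$$
By Tate–Nakayama duality this group injects into $\mathrm{Hom}(T(F),C)$. So the commutator is trivial exactly when $\Xi_T(t)$ has a rational point. ∎

## 3. Endoscopic spaces and transfer factors

Let $\mathcal T_0$ be the group attached to $T_0$. It carries an action of $W\rtimes\Gamma$. For $y\in Y^\sharp$ put $\lambda_y=b(y,\cdot)/n\in X^*(T_0)$, and define
$$\nu(t,\xi)(y)=\xi(y)\lambda_y(t)^{-1}\in C.$$
There is an equivariant exact sequence
$$1\to T^\sharp\to\mathcal T_0\xrightarrow{\nu}\mathrm{Hom}(Y^\sharp,C)\to1.$$
Indeed, $\nu$ is already onto on $\ker\pi=\mathrm{Hom}(Y,C)$. On $\ker\nu$, taking $y\in nY$ shows that $\xi$ has values in $\mathbb G_m$. So $\ker\nu$ is diagonalizable, with character group
$$(X^*(T_0)\oplus Y)/\{(\lambda_y,-y):y\in Y^\sharp\}\cong X^*(T_0)+\tfrac1nb(Y,\cdot).$$
This is the lattice dual to $Y^\sharp$. We identify $\mathrm{Lie}\,T^\sharp$ with $\mathfrak t_0$ through $\pi$.

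An *endoscopic datum* is a pair $\mathfrak e=(\omega,\rho)$ as follows. The element $\omega\in\mathrm{Hom}(Y^\sharp,C)$ defines the root system
$$\Phi_H=\{\alpha\in\Phi:\omega(n_\alpha\alpha^\vee)=1\},$$
with Weyl group $W_H$. The map $\rho:\Gamma\to W\rtimes\Gamma$ is a section whose image fixes $\omega$ and preserves the positive roots of $\Phi_H$. Sections over $\Gamma$ are always continuous homomorphisms. These pairs are the endoscopic triples of $G^\sharp$ whose endoscopic element has finite order. The quasi-split group $H$ has cocharacter lattice $Y^\sharp$, roots $\alpha/n_\alpha$ for $\alpha\in\Phi_H$, and Galois action $\rho$.

Let $\alpha\in\Phi_H$ and $q_\alpha=n_\alpha Q(\alpha^\vee)/n$, an integer prime to $n_\alpha$. For $x=(t,\xi)\in\nu^{-1}\langle\omega\rangle$ we have $\xi(\alpha^\vee)^{n_\alpha}=\alpha(t)^{q_\alpha}$. Raising this to the power $n/n_\alpha$ shows that $\xi(\alpha^\vee)\in\mathbb G_m$. So there is a unique $\alpha^\sharp(x)\in\mathbb G_m$ with
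$$\alpha^\sharp(x)^{n_\alpha}=\alpha(t),\qquad\alpha^\sharp(x)^{q_\alpha}=\xi(\alpha^\vee).$$
The character $\alpha^\sharp$ extends the root $\alpha/n_\alpha$. Checking both components, we see that the reflection in $\alpha$ acts by
$$x\mapsto x\cdot(n_\alpha\alpha^\vee)(\alpha^\sharp(x))^{-1}.$$
For $x=(t,\xi)\in\mathcal T_\omega:=\nu^{-1}(\omega)$, the definitions give the identity on which descent rests:
$$\{\alpha\in\Phi_H:\alpha^\sharp(x)=1\}=\{\alpha\in\Phi:\alpha(t)=1,\ \xi(\alpha^\vee)=1\}.\tag{4}$$

Let $\mathcal Z\subset\nu^{-1}\langle\omega\rangle$ be the common kernel of the $\alpha^\sharp$ for $\alpha$ simple in $\Phi_H$. It is fixed by $W_H$, so all the $\alpha^\sharp$ are trivial on it. It is an extension of $\langle\omega\rangle$ by $Z(H)$. Give it the Galois action $\rho$, and let $H^\natural$ be the component over $\omega$ of
$$(H\times\mathcal Z)/Z(H).$$
Similar spaces occur in twisted endoscopy [W3]. Over $\bar F$, the space $H^\natural$ is a central translate of $H$. Its adjoint quotient $\mathfrak c_H=\mathcal T_\omega/W_H$ has a finite map to $\mathfrak c$. Call $\delta\in H^\natural$ *$G$-regular* if its image is a regular semisimple class.

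Every section $j:\Gamma\to W_H\rho(\Gamma)$ is the Galois action of a maximal torus of $H$ [Ko1, Cor. 2.2]. Hence:

**(R)** A point of $\mathcal T_\omega(\bar F)$ fixed by $j(\Gamma)$ is represented by an element of $H^\natural(F)$ centralizing a maximal torus of type $j$.

### Transfer factors

Let $\delta\in H^\natural(F)$ be $G$-regular, with class represented by $x\in\mathcal T_\omega(\bar F)$. Write $\varsigma(\delta)$ for the value of $\varsigma$ at the image of $\delta$. Let $\gamma\in G(F)$ lie under it, and put $T=G_\gamma$.

There is a unique isomorphism $T_0\to T$ over $\bar F$ that is induced by conjugation and sends $\pi(x)$ to $\gamma$. It carries $x$ to a point $x_\delta\in\mathcal T$ that is independent of $x$.

This point is rational. For $\sigma\in\Gamma$, some element of $W_H\rho(\sigma)$ fixes $x$. It is the only element of $W\sigma$ fixing $\pi(x)$, so it is the action of $\sigma$ transported from $T$.

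Define
$$\Delta\big(\delta,\ z\,c_g^{x_\delta}(\varsigma(\delta))\big)=z\qquad(z\in C,\ g\in(G/T)(F)).$$
By (3), this is invariant under conjugation in the second variable. The right side of (1) is
$$f^{\mathfrak e}(\delta)=|D^G(\gamma)|^{1/2}\int_{(G/T)(F)}f\big(c_g^{x_\delta}(\varsigma(\delta))\big)\,dg.\tag{5}$$
Replacing $\varsigma(\delta)$ by a $G(F)$-conjugate does not change it.

## 4. Results on Lie algebras

Let $L$ be quasi-split. Let $(\kappa,j)$ be an ordinary endoscopic datum for $L$, with group $L'$ and roots $\Psi=\{\alpha:\kappa(\alpha^\vee)=1\}$. Let $M$ be a quasi-split group whose root datum is obtained from that of $L'$ by an equivariant passage to a commensurable lattice and the rescaling $\alpha\mapsto\alpha/n_\alpha$. The simply connected derived covers of $L'$ and $M$ form a nonstandard endoscopic pair [W2]. The Lie algebras $\mathfrak l'$ and $\mathfrak m$ have the same regular semisimple stable classes.

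Fix a Kostant slice in $\mathfrak l$. For an $L$-regular $Z\in\mathfrak m(F)$, let $X$ be the corresponding point of the slice. Put $T=L_X$ and transport $\kappa$ to $T$. For an $L$-torsor $P$, a point $g\in(P/T)(F)$ gives a $T$-torsor $P_g$ and an element $gXg^{-1}$ of the twisted Lie algebra $\mathfrak l_P(F)$. For $\phi\in C_c^\infty(\mathfrak l_P(F))$ put
$$\phi^\kappa(Z)=|D^L(X)|^{1/2}\int_{(P/T)(F)}\langle P_g,\kappa\rangle^{-1}\phi(gXg^{-1})\,dg.$$
The weight is a Langlands–Shelstad transfer factor for $\kappa^{\pm1}$, by [Ko3, Thm. 5.1] and [Ka, §2.2].

We use two theorems of Waldspurger and Ngô ([W1], [W2, §1.8], [W3, §4.10], [N]). Each is the composite of a standard statement for $(L,L')$ and a nonstandard one for $(L',M)$.

**(L1)** There is $\phi^M\in C_c^\infty(\mathfrak m(F))$ with $\phi^\kappa=SO(\phi^M)$.

**(L2)** If $\phi^\kappa=SO(\phi^M)$, then $(\hat\phi)^\kappa=e\cdot SO(\widehat{\phi^M})$ for a nonzero constant $e$. The Fourier transforms are unitary and use invariant forms that agree on Cartan subalgebras.

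Suppose $P$ is trivial, all groups are unramified, $p$ is large, the forms are perfect over $O$, and the additive character has conductor the maximal ideal. Then
$$e=(-1)^{\mathrm{rk}_FL-\mathrm{rk}_FM}.$$
For $(L,L')$ this is [KV, Prop. 4.2.2]. For $(L',M)$ the constant is $1$, as one sees by applying (L2) to Ngô's nonstandard fundamental lemma.

The centres of the Lie algebras are only parameters in these statements. So $\kappa$ and $P$ may be given on any group $L_1\to L$ with the same adjoint group.

Now let $L$ be reductive over $O$, with $p$ large, $P$ trivial and the slice defined over $O$. Let $\mathrm{Fr}$ be a Frobenius element. For $w\in W_L\mathrm{Fr}$, let $\mathcal G_w$ be the Green function of the maximal torus of type $w$ in $L_k$ [DL]. Through reduction and $\exp$, view it as a function on the topologically nilpotent elements of $\mathfrak l(O)$, extended by zero. For a $W_L$-invariant function $\varphi$ on $W_L\mathrm{Fr}$, put
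$$\mathcal G^L_\varphi=\frac1{\mathrm{vol}(L(O))\,|W_L|}\sum_w\varphi(w)\mathcal G_w.$$
Call $j$ *unramified* if inertia acts trivially through it on cocharacters.

**Lemma 3.** If $j$ is ramified, then $(\mathcal G_\varphi^L)^\kappa=0$. Otherwise $(\mathcal G^L_\varphi)^\kappa=SO(\mathcal G^M_{\varphi'})$, where $\varphi'$ is the restriction of $\varphi$ to $W_\Psi j(\mathrm{Fr})$.

*Proof.* This is the argument of [KV], extended to $M$. We may assume that $\mathcal G_\varphi^L=\mathcal G_w/\mathrm{vol}(L(O))$. Choose a regular element $\bar V$ of the Cartan algebra over $\bar k$ fixed by $w$. Let $\phi$ be $\mathrm{vol}(L(O))^{-1}$ times the characteristic function of the elements of $\mathfrak l(O)$ whose reduction is geometrically conjugate to $\bar V$.

A stable class meeting the support of $\phi$ has an unramified centralizer $T$. It meets $\mathfrak l(O)$ in a single $L(O)$-orbit, which contains its Kostant point. So $\phi^\kappa=\mathrm{vol}(T(O))^{-1}$ on such classes, and $\phi^\kappa=0$ elsewhere.

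If $j$ is ramified, no such class comes from $\mathfrak m$, so $\phi^\kappa=0$. Otherwise $\phi$ transfers to the sum of the analogous functions on $\mathfrak m(O)$ attached to the points $v\bar V$, where
$$v\in W_\Psi\backslash W_L,\qquad vwv^{-1}\in W_\Psi j(\mathrm{Fr}).$$
Here we use that isogenous tori over $k$ have equally many points.

By Springer's hypothesis ([Kz]; see [KV, Thm. 7.2.3]), on topologically nilpotent elements
$$\hat\phi=(-1)^{\mathrm{rk}_FL-\mathrm{rk}_FT}\,q^{-\dim T/2}\,\mathcal G_w/\mathrm{vol}(L(O)).$$
The same holds for $M$. Apply (L2). The signs cancel, so $\mathcal G^L_\varphi$ transfers to $0$ in the ramified case and to $\sum_v\mathcal G_{vwv^{-1}}/\mathrm{vol}(M(O))=\mathcal G^M_{\varphi'}$ otherwise. ∎

## 5. Proof of Theorem A

The function $f^{\mathfrak e}$ has relatively compact support in $\mathfrak c_H(F)$, since $\mathfrak c_H\to\mathfrak c$ is finite. By a locally constant partition of unity, it suffices to realize $f^{\mathfrak e}$ as a stable orbital integral near each $\mathsf a\in\mathfrak c_H(F)$. An element of a Lie algebra is called *small* if its invariants are close to $0$.

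### Step 1. The points near $\mathsf a$

Choose $x_0=(t_0,\xi_0)\in\mathcal T_\omega(\bar F)$ over $\mathsf a$. Let $\Psi$ be the root system (4) for $x_0$, and let $\mathcal W$ be the stabilizer of $x_0$ in $W_H\rho(\Gamma)$. Then $\mathcal W=W_\Psi\rtimes\mathcal W^+$, where $\mathcal W^+$ preserves the positive roots of $\Psi$. Put $\Omega=\mathcal W^+\cap W_H$.

A $G$-regular rational point near $\mathsf a$ is represented by $x_0\exp Z$, where $Z\in\mathfrak t_0(\bar F)$ is small and unique up to $W_\Psi\rtimes\Omega$. The stabilizer of $Z$ in $\mathcal W$ is the image of a section over $\Gamma$. Its projection $j:\Gamma\to\mathcal W^+$, taken up to $\Omega$-conjugacy, is the *type* of the point. There are finitely many types, since $\Gamma$ is topologically finitely generated.

Fix $j$. By (R), $x_0$ is represented by some $\delta_0\in H^\natural(F)$ whose connected centralizer $M$ is quasi-split, with roots $\alpha/n_\alpha$ for $\alpha\in\Psi$ and Galois action $j$. The map $Z\mapsto\delta_0\exp Z$ sends the small $G$-regular stable classes of $\mathfrak m(F)$ onto the nearby points of type $j$. Each fibre has $m_j$ elements, where $m_j$ is the order of the centralizer of $j(\Gamma)$ in $\Omega$.

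### Step 2. The normalization descends

For small $X\in\mathfrak g(F)$, let $\mathrm{Exp}(X)$ be the $n$-th power of any lift of $\exp(X/n)$ to $\tilde G$. This is a continuous, conjugation-equivariant lift of $\exp$.

By the Jordan decomposition, $\varsigma(\delta_0)=\tilde s\,\mathrm{Exp}(N)$. Here $s$ is semisimple and $N$ is regular nilpotent in the Lie algebra of $L=G_s$. In particular $L$ is quasi-split. It is the full centralizer of $s$, since $G_{\rm der}$ is simply connected. Conjugating $s$ to $t_0$ identifies $W_L\rtimes\Gamma$ with the stabilizer of $t_0$ in $W\rtimes\Gamma$, which contains $\mathcal W$.

Take a Kostant slice $\mathcal S\subset\mathfrak l$ through $N$. The map
$$G(F)\times\mathcal S(F)\to\tilde G,\qquad(h,X)\mapsto h\,\tilde s\,\mathrm{Exp}(X)\,h^{-1}$$
is a submersion at $(1,N)$. The induced map $\mathcal S(F)\to\mathfrak c(F)$ is a local isomorphism at $N$. Let $\delta=\delta_0\exp Z$ with $Z$ small, and let $X\in\mathcal S(F)$ correspond to $Z$. By continuity, $\varsigma(\delta)$ is conjugate to $\tilde s\,\mathrm{Exp}(X)$. We use this representative in (5).

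Transported to $T=L_X$, both $x_0$ and $\exp(Z/n)$ are rational, and $x_\delta=x_0\exp(Z/n)^n$. Lemma 1(a) and multiplicativity give
$$c_g^{x_\delta}(\tilde s\,\mathrm{Exp}X)=c_g^{x_0}(\tilde s)\,\mathrm{Exp}(gXg^{-1}).\tag{6}$$

### Step 3. The factor $c_g^{x_0}(\tilde s)$ is an ordinary transfer factor

Fix $y\in(G/L)(F)$, with associated $L$-torsor $P=yL$. We construct a homomorphism $L_1\to L$, inducing an isomorphism of adjoint groups, such that $P$ lifts to an $L_1$-torsor $P_1$ and $\Xi_{L_1}(s)$ has a rational point $\zeta$.

Put $\Pi=\pi_1L$ and
$$E=\{(v,a)\in\Pi\times\bar F^\times:a^n=b_s(v)\}.$$
This finitely generated Galois module surjects onto $\Pi$ with finite kernel. Recall the functorial bijection $H^1(F,L)=(\Pi_\Gamma)_{\rm tors}$ [Ko2, Thm. 1.2]. The class of $P$ is therefore the image of some $\tilde v\in E$ whose class in $E_\Gamma$ is torsion.

Choose a finite quotient $D$ of $\Gamma$ through which $\Gamma$ acts on $E$, and put $\Sigma=\sum_{d\in D}d$. The element $\Sigma\tilde v$ is torsion. Enlarging $D$ multiplies it by the degree of the enlargement, so we may assume $\Sigma\tilde v=0$. Then $1\mapsto\tilde v$ defines a map
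$$\Pi_1:=\mathbb Z[D]/\mathbb Z\Sigma\to E.$$
The module $\Pi_1$ is torsion-free and has finite coinvariants.

Let $L_1\to L$ be the quasi-split group with cocharacter lattice $Y_1=Y\times_\Pi\Pi_1$ and coroots $(\alpha^\vee,0)$. Then $\pi_1L_1=\Pi_1$, so $P$ lifts. By Lemma 1(b), the composite $\Pi_1\to E\to\bar F^\times$ is a rational point $\zeta$ of $\Xi_{L_1}(s)$. This completes the construction.

Now put
$$\kappa=\xi_0\zeta^{-1}\in\mathrm{Hom}(Y_1,C),\qquad\tilde s_y=c_{P_1}^\zeta(\tilde s).$$
Neither depends on $Z$. The element $\kappa$ is fixed by $\mathcal W$, and $\kappa(\alpha^\vee)=\xi_0(\alpha^\vee)$ for the roots $\alpha$ of $L$. By (4), $(\kappa,j)$ is an endoscopic datum for $L_1$ with root system $\Psi$. So we are in the situation of §4, with the group $M$ of Step 1.

Let $T_1\subset L_1$ be the maximal torus over $T$. A point $g\in(G/T)(F)$ over $y$ is a point of $P/T=P_1/T_1$. It thus gives a reduction $P_{1,g}$ of $P_1$ to $T_1$. The maps $c_g^{x_0}$ and $c_{P_1}^\zeta$ are the evaluations on $P_{1,g}$ of two points of $\Xi_{T_1}(s)$. By Lemma 1(b), their ratio is $\kappa$ for every $T$. Hence (2) gives
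$$c_g^{x_0}(\tilde s)=\langle P_{1,g},\kappa\rangle\,\tilde s_y.\tag{7}$$

### Step 4. The integral descends

Decompose (5) along $(G/T)(F)\to(G/L)(F)$. The target is a finite union of orbits $G(F)/L_P(F)$, where $L_P$ is the centralizer of $ysy^{-1}$. For small $X$, the ratio $|D^G(s\exp X)|/|D^L(X)|$ is constant. By (6) and (7), the orbit of $y$ contributes a constant times
$$|D^L(X)|^{1/2}\int_{G(F)/L_P(F)}\int_{(P/T)(F)}\langle P_{1,g},\kappa\rangle^{-1}f\big(h\tilde s_y\mathrm{Exp}(gXg^{-1})h^{-1}\big)\,dg\,dh.$$
The inner integral depends only on $hL_P(F)$, since it is the integral over the fibre at $hy$.

By Harish-Chandra's compactness lemma, the contributing cosets lie in a compact set independent of the small element $X$. Choose $\beta\in C_c^\infty(G(F))$ with integral $1$ over each of these cosets. On a small invariant open and closed neighbourhood of $0$ in $\mathfrak l_P(F)$, put
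$$\phi_y(X')=\int_{G(F)}\beta(h)f\big(h\tilde s_y\mathrm{Exp}(X')h^{-1}\big)\,dh,$$
and extend by zero. This function is locally constant and compactly supported. The contribution of $y$ is a constant times $\phi_y^\kappa(Z)$.

Apply (L1) and sum over the orbits. We obtain $\phi_j\in C_c^\infty(\mathfrak m(F))$, supported on small elements, such that
$$f^{\mathfrak e}(\delta_0\exp Z)=SO_Z(\phi_j)\quad\text{for all sufficiently small $G$-regular }Z.$$

### Step 5. Gluing

We argue as in [LS, §2.2]. The map $(h,Z)\mapsto h\delta_0\exp(Z)h^{-1}$ is a submersion for $h\in H(F)$ and small $Z\in\mathfrak m(F)$. Push forward the product of a smooth compactly supported probability measure on $H(F)$ and $\phi_j(Z)\,dZ$. The result has a density $f_j\in C_c^\infty(H^\natural(F))$.

Both measures have the same image on $\mathfrak c_H(F)$. Weyl's integration formula therefore gives
$$SO_\delta(f_j)=d_j\sum_{Z\mapsto\delta}SO_Z(\phi_j)$$
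with a constant $d_j>0$, the sum being over stable classes. Near $\mathsf a$, this equals $d_jm_jf^{\mathfrak e}(\delta)$ on points of type $j$, and $0$ on other points. So $\sum_jf_j/(d_jm_j)$, summed over the types, realizes $f^{\mathfrak e}$ near $\mathsf a$. This proves (1).

### Step 6. The transfers determine the orbital integrals

Suppose all $f^{\mathfrak e}$ vanish. Fix a regular semisimple stable class, its representative $\tilde\gamma$ given by $\varsigma$, and $T=G_\gamma$. If $\gamma\notin\pi(\mathcal T(F))$, the same holds throughout the stable class. By Lemma 2, all orbital integrals of $f$ on that class then vanish.

Otherwise choose $x\in\mathcal T(F)$ over $\gamma$. Every such point is some $x_\delta$. To see this, transport $x$ and the Galois action of $T$ to $\mathcal T_0$, and put $\omega=\nu(x)$. Modify the action by $W_H$ so that it preserves the positive roots of $\Phi_H$. This gives $\rho$, and (R) gives $\delta$.

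Applying this to every $\kappa x$ and using (2), we get
$$\sum_{g\in G(F)\backslash(G/T)(F)}\langle P_g,\kappa\rangle^{-1}O_{c_g^x(\tilde\gamma)}(f)=0$$
for all $\kappa\in\mathrm{Hom}(X_*(T),C)^\Gamma$. The classes $P_g\in H^1(F,T)$ are distinct, and every character of $H^1(F,T)$ occurs. So every term vanishes. ∎

## 6. Proof of Theorem B

### 6.1. The general statement

Let $\varphi$ be a $W$-invariant function on the pairs $(w,t)$ with $w\in W\mathrm{Fr}$, $t\in T_0(\bar k)$ and $wt=t$. For a Jordan decomposition $su\in G(k)$, conjugate $s$ to $t\in T_0(\bar k)$ and put
$$R_\varphi(su)=\frac1{|W_{G_s}|}\sum_w\varphi(w,t)\,\mathcal G_w^{G_s}(u).\tag{8}$$
Here $w$ runs over the Frobenius coset of $W_{G_s}$.

By [DL, Thm. 4.2], the Deligne–Lusztig character $R_S^\theta$ is obtained from
$$\varphi(w,t)=\sum_{v\in W,\ v^{-1}wv=w_S}\theta(v^{-1}t),$$
where $w_S$ is the type of $S$. The choice $\varphi=1$ gives $R_\varphi=1$, since the average of the Green functions is $1$. Let $f_\varphi$ be the test function supported on $\mu_nK$ that equals the inflation of $R_\varphi/\mathrm{vol}(K)$ on $K$.

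Call $\mathfrak e$ unramified if $\rho$ is. In that case the prime-to-$p$ torsion of $\nu^{-1}\langle\omega\rangle$ is Zariski dense and fixed by inertia. So $H$, $\mathcal Z$ and $H^\natural$ extend smoothly over $O$.

Apply (8) to $H^\natural(k)$, using connected centralizers and the function $(w,x)\mapsto\varphi(w,\pi x)$. Inflate to $H^\natural(O)$, divide by $\mathrm{vol}(H(O))$, and call the result $f_\varphi^H$. If $\mathfrak e$ is ramified, put $f_\varphi^H=0$.

**We prove that $f_\varphi^H$ is a transfer of $f_\varphi$.** The case $\varphi=1$ is the unit fundamental lemma. For the principal datum, the statement says that $R_S^\theta$ transfers to $R_{S^\sharp}^{\theta\circ\pi}$, where $S^\sharp\subset G^\sharp_k$ has type $w_S$.

### 6.2. Proof

Since $p$ is large, $\exp$ identifies topologically nilpotent with topologically unipotent elements in all the groups that occur.

We use the following standard fact (cf. [Ko2, Prop. 7.1]). If $\delta_0\in H^\natural(O)$ has finite order prime to $p$, then $M=H_{\delta_0}$ is reductive over $O$, and
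$$\{h\in(H/M)(F):h\delta_0h^{-1}\in H^\natural(O)\}=H(O)/M(O).\tag{9}$$
Indeed, the orbit map $H/M\to H^\natural$ is finite over $O$, and Lang's theorem applies to $M$. The same holds for $G$.

Let $\delta$ be $G$-regular, represented by $x\in\mathcal T_\omega(\bar F)$. If $\pi(x)$ is not integral, both sides of (1) vanish. Otherwise take the topological Jordan decomposition $x=x_0\exp Z$, with $x_0=(t_0,\xi_0)$ of finite order prime to $p$. By uniqueness, the stabilizer of $x$ fixes $x_0$ and $Z$. So $\Psi$, $\mathcal W$ and $j$ are defined as in Step 1.

Write the topological Jordan decomposition $\varsigma(\delta)=s\exp X$ in $K$, and put $L=G_s$. The splitting agrees with $\mathrm{Exp}$ on topologically unipotent elements of $K$, since $\exp(X'/n)\in K$ whenever $\exp X'\in K$. Because $\varsigma$ is integral, $X$ has regular nilpotent reduction in $\mathfrak l(k)$. By Hensel's lemma it is $L(O)$-conjugate to a point of a Kostant slice defined over $O$.

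By (9) for $G$, only the fibres over $K/L(O)$ contribute to (5), and they contribute equally. On the fibre over the identity coset, $P$ is trivial. So in Step 3 we can take $L_1=L_{\rm sc}$, and $\kappa$ is the restriction of $\xi_0$ to the coroot lattice. Also $|D^G(s\exp X)|=|D^L(X)|$. Formulas (6), (7) and (8) now give
$$f_\varphi^{\mathfrak e}(\delta)=\big(\mathcal G^L_{\varphi(\cdot,\bar t_0)}\big)^\kappa(Z).\tag{10}$$

*Suppose $j$ is ramified.* This is automatic if $\rho$ is ramified, because $j(\sigma)\in W_H\rho(\sigma)$. Then (10) vanishes by Lemma 3. If $\rho$ is unramified, the stable class of $\delta$ cannot meet $H^\natural(O)$. Otherwise the topological Jordan decomposition there would give an unramified connected centralizer of type $j$. So both sides of (1) vanish.

*Suppose $j$ is unramified.* Then $\rho$ is unramified. By Lang's theorem and lifting of tori, $H$ has a maximal torus over $O$ of type $j(\mathrm{Fr})$. Through it, $x_0$ gives an element $\delta_0\in H^\natural(O)$. Its connected centralizer $M$ has roots $\alpha/n_\alpha$ for $\alpha\in\Psi$, and Galois action $j$.

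Represent $Z$ in $\mathfrak m(F)$ by the Kostant section. Then $\delta$ is stably conjugate to $\delta_0\exp Z$. Formulas (8) and (9) give
$$SO_\delta(f_\varphi^H)=SO_Z(\mathcal G^M_{\varphi'}),$$
where $\varphi'$ is the restriction of $\varphi(\cdot,\bar t_0)$ to $W_\Psi j(\mathrm{Fr})$. By Lemma 3 this equals (10). ∎

## 7. The canonical normalization

Let $G$ be split, semisimple, simply connected and pinned, with simple roots $\alpha_1,\dots,\alpha_r$. Unipotent subgroups lift uniquely to $\tilde G$. Write $x_{\pm i}(a)$ for the lifted root elements, and put
$$w_i(a)=x_i(a)x_{-i}(-a^{-1})x_i(a),\qquad h_i(a)=w_i(a)w_i(-1).$$
By [St], the elements $\prod_ix_i(a_i)w_i(-1)$ define a normalization $\varsigma$. It is integral in the situation of Theorem B.

**Theorem C.** Use this normalization.

(a) There are a function $\eta:G^\sharp(F)/\mathrm{im}\,G^\sharp_{\rm sc}(F)\to C$ and a homomorphism $\iota$, lifting $\pi$, from $T^\sharp(F)$ to the centre of $\tilde T_{0,C}$, with the following property. For every genuine character $\chi$ of that centre and every transfer $f^\sharp$ of $f$ to $G^\sharp$,
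$$\mathrm{tr}\,I(\chi)(f)=\big|[Y:Y^\sharp]\big|_F^{1/2}\ \mathrm{tr}\,I^\sharp(\chi\circ\iota)(\eta f^\sharp).$$
Here $I$ and $I^\sharp$ are the normalized principal series.

(b) Suppose all data are defined over a totally imaginary number field $\dot F\supset\mu_n$. Let $\delta\in H^\natural(\dot F)$ be $G$-regular and correspond to $\gamma'\in G(\dot F)$. For the canonical adelic lift $(\tilde\gamma'_v)$, almost all factors $\Delta_v(\delta,\tilde\gamma'_v)$ equal $1$, and their product is $1$.

*Proof.* (a) For $t=\prod\alpha_i^\vee(t_i)$ put $\mathbf h(t)=h_1(t_1)\cdots h_r(t_r)$. Let $U$ and $U^-$ be the lifted maximal unipotent subgroups. The Steinberg relations give
$$x_{-i}(a^{-1})h_i(a)=x_i(a)w_i(-1)x_i(a^{-1}).$$
Hence $\prod_ix_{-i}(t_i^{-1})h_i(t_i)$ lies both in $U^-\mathbf h(t)$ and in $Uw_1(-1)\cdots w_r(-1)U$. The latter set injects into $G(F)$, and each of its elements is $U$-conjugate to a point of the cross-section [HL]. So for regular $t$, the value of $\varsigma$ at $t$ is conjugate to $\mathbf h(t)$. Since $H^1(F,T_0)=0$, identity (1) reads
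$$O_\delta(f^\sharp)=O_{\mathbf h(\pi\delta)}(f)\qquad(\delta\in T^\sharp(F)\ G\text{-regular}).$$

With the appropriately normalized Hilbert symbol, the cocycle of $\mathbf h$ is
$$\prod_i(t_i,t_i')^{Q(\alpha_i^\vee)}\prod_{i>l}(t_i,t_l')^{b(\alpha_i^\vee,\alpha_l^\vee)}.$$
It is bimultiplicative, and its pull-back to $T^\sharp(F)$ is symmetric. It is trivial when either argument is $\alpha_i^\vee(a^{n_{\alpha_i}})$, since $Q(\alpha_i^\vee)$ divides $b(\alpha_i^\vee,\cdot)$. So it descends to
$$T^\sharp(F)/\mathrm{im}\,T^\sharp_{\rm sc}(F)=G^\sharp(F)/\mathrm{im}\,G^\sharp_{\rm sc}(F).$$
As $C$ is divisible, it is the coboundary of some $\eta$. Then $\iota(\delta)=\eta(\delta)^{-1}\mathbf h(\pi\delta)$ is a homomorphism, and $O_\delta(\eta f^\sharp)=O_{\iota(\delta)}(f)$.

Put $m=[Y:Y^\sharp]$. Since $nY\subset Y^\sharp$, the map $\pi:T^\sharp(F)\to T_0(F)$ has kernel of order $m$, Jacobian $|m|_F$, and image of index $m^2/|m|_F$. The preimage of this image is the centre of $\tilde T_0$ (see [GG]). So the irreducible representation of $\tilde T_0$ with central character $\chi$ has character $m|m|_F^{-1/2}\chi$, supported on the centre. The formula for induced characters gives
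$$\mathrm{tr}\,I(\chi)(f)=m|m|_F^{-1/2}\cdot\frac{|m|_F}m\int_{T^\sharp(F)}\chi(\iota\delta)\,O_\delta(\eta f^\sharp)\,d\delta,$$
which is the assertion.

(b) The point $\gamma$ of the cross-section over $\delta$ is a product of rational root elements. So $(\varsigma_v(\delta))_v$ is its canonical adelic lift. The points $x_\delta$ and $g\in G/T$ with $\gamma'=g\gamma g^{-1}$ are defined over $\dot F$. The path defining $c_g^{x_\delta}$ is therefore defined over a ring of $S$-integers, with finite coefficients.

The canonical splittings over $G(\dot F)$, and over $G(O_v)$ for almost all $v$, consist of the null-homotopies defined over $\dot F$ and $O_v$ respectively [De, Zh]. Composition with our path preserves both kinds. This gives both assertions. ∎
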